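\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\usepackage[letterpaper,hmargin=1.0in,vmargin=1.0in]{geometry}
\parskip \smallskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\numberwithin{equation}{section}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\S{\mathbb{S}}
\newcommand{\bo}{\mathbf{0}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sR}{\mathsf{R}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\dfc}{def}

\begin{document}
\title[Bigeodesics in dynamical LPP]{Absence of Exceptional Times for Bigeodesics in Dynamical Last Passage Percolation via Random Walk Comparison}
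\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study exponential last passage percolation on $\Z^2$ with weights resampled at the rings of independent Poisson clocks. At a fixed time, the only bi-infinite geodesics are the horizontal and vertical lines. Bhatia asked whether others appear at exceptional times, and showed that the question is borderline: with probability at least $c/\log N$, the origin lies in the middle of a geodesic of length $N$ at some time in $[0,1]$. We prove the matching upper bound $C/\log N$ and deduce that there are almost surely no exceptional times. The main ingredient is a static estimate, sharp up to a constant, for the probability that an edge lies on a path which is nearly optimal at every scale. It is obtained by comparing weight profiles near their maxima with random walks.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

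Geodesics in planar random metrics tend to merge, so that the long ones occupy a very small part of the plane. The best known expression of this principle is the absence of bigeodesics, that is, of bi-infinite paths all of whose finite segments are optimal. For exponential last passage percolation (LPP) this was proved in \cite{BHS22,BBS20}.

An almost sure property may nevertheless fail at random times when the environment evolves by a stationary dynamics. This is the subject of dynamical percolation \cite{HPS97}, where critical planar percolation is known to have infinite clusters at exceptional times \cite{SS10,GPS10}. The corresponding question for bigeodesics in LPP was raised and studied by Bhatia \cite{Bha25a,Bha25b}. The purpose of this article is to answer it for the exponential model.

Our starting point is the method by which Basu, Ganguly and Zhang \cite{BGZ21} found the temporal correlation exponent for flat initial data. They decide whether a long geodesic feels a small region by looking at a weight profile computed outside a slab, and they control the near maxima of this profile by Brownian comparison. We run a version of that argument inductively through all scales.

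\subsection{Model Definition and Main Results}
Let $\omega=\{\omega_v:v\in\Z^2\}$ be i.i.d.\ exponential variables of mean one. The weight $\wt(\gamma)$ of an up/right path $\gamma$ is the sum of $\omega_v$ over all its vertices. For $u\preceq v$ (coordinatewise), $T_{u,v}$ is the largest weight of a path from $u$ to $v$, and a path attaining it is a \emph{geodesic}. An infinite path is a geodesic if all its finite segments are. Horizontal and vertical lines are always bigeodesics; any other bigeodesic is called \emph{non-trivial}. We write $|v|$ for the $\ell^1$ norm.

Give each vertex an independent Poisson clock of rate one, and replace its weight by a fresh exponential variable whenever the clock rings. This defines a stationary reversible process $(\omega^t)_{t\ge0}$, called dynamical exponential LPP.

\begin{maintheorem}\label{t:main}
Almost surely, there is no $t\ge0$ for which $\omega^t$ has a non-trivial bigeodesic.
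\end{maintheorem}

We treat separately geodesics whose directions stay away from the axes and geodesics that approach an axis. For the former we have a quantitative bound. For $L>1$ put $Q_N=[N/L,LN]^2$.

\begin{theorem}[Hitting Probability]\label{t:hit}
For each $L>1$ there is $C$ such that for all $N\ge2$,
\[
\P\big(\text{for some }t\in[0,1],\text{ a geodesic of }\omega^t\text{ from }-Q_N\text{ to }Q_N\text{ contains }\bo\big)\le\frac{C}{\log N}.
\]
\end{theorem}

The lower bound of \cite{Bha25a} shows that the order $1/\log N$ is sharp. The second result rules out the axis directions.

\begin{theorem}[Axis Directions]\label{t:axis}
Almost surely the following holds for every $t\ge0$. Let $\gamma$ be a semi-infinite up/right geodesic of $\omega^t$ starting from $u$ which is not a straight ray, and let $u+v^{(j)}$ be its vertex with $|v^{(j)}|=2^j$. Then
$\liminf_{j\to\infty}2^{-j}\min(v^{(j)}_1,v^{(j)}_2)>0$.
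\end{theorem}

\begin{proof}[Proof of Theorem \ref{t:main}]
By stationarity it is enough to consider $t\in[0,1]$. A non-trivial bigeodesic has both a horizontal and a vertical edge. Choose vertices $u$ before and $u'$ after these two edges. Apply Theorem \ref{t:axis} to the part following $u$, and its rotation by $\pi$ to the part preceding $u'$. We find an integer $L$ such that the bigeodesic meets both $u+Q_{2^j}$ and $u-Q_{2^j}$ for all large $j$. For fixed $u$ and $L$ this event has probability zero, by Theorem \ref{t:hit} and Fatou's lemma. There are countably many pairs $(u,L)$.
\end{proof}

\subsection{Background and Related Results}
The two static proofs that there are no non-trivial bigeodesics use different tools. The one in \cite{BHS22} rests on moderate deviations and coalescence, and the one in \cite{BBS20} on comparison with stationary models. From the latter we borrow the device of bounding a profile by two random walks, one on each side of the origin, which turn out to be independent. The static form of Theorem \ref{t:axis} is known; see \cite{BHS22,JRS23}.

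Ganguly and Hammond \cite{GH24} identified $n^{-1/3}$ as the time scale on which a geodesic of length $n$ changes in dynamical Brownian LPP. Noise sensitivity of passage times is studied in \cite{AHT26}, and a dynamics on the directed landscape in \cite{Bha26b}.

The work closest to ours is Bhatia's. In \cite{Bha25a} he proved the lower bound of order $1/\log N$ for the present model. He observed that a lower bound of constant order would produce exceptional times, and conjectured that these, if there are any, form a set of Hausdorff dimension zero. For a dynamical version of Brownian LPP he proved in \cite{Bha25b} that the dimension is at most $1/2$, and is zero for bigeodesics in a fixed direction. The recent paper \cite{Bha26a} estimates the region swept out by geodesics of that model during an interval of time. It combines a stability estimate for passage times with a scale by scale count of alternative routes, and this count is close in spirit to our Proposition \ref{p:static}. As far as we know, whether the exceptional set is empty had not been decided in either model, and a bound on its dimension cannot decide this. Our results concern the exponential model only.

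\section{Outline of the proof and the key technical ingredients}\label{s:outline}

We begin with the heuristic that makes the problem borderline. A geodesic of length $n$ determines its direction up to $n^{-1/3}$. For each of the $n^{1/3}$ distinguishable directions, it passes through the origin with probability about $n^{-2/3}$. So at a fixed time the origin is on such a geodesic with probability about $n^{-1/3}$. This state lasts for a time $n^{-1/3}$, and hence is expected to occur a bounded number of times in $[0,1]$. An estimate that loses a factor $n^{o(1)}$ therefore cannot settle the question.

\noindent\textbf{Reduction to a static estimate:}
Call a path through the origin \emph{nearly optimal at all scales} if, for each $r\le n$, its portion within distance $r$ of the origin falls short of the best weight by at most $\delta r^{1/2}n^{-1/6}$. A change of $\omega$ of Euclidean size $s$ alters this shortfall by $O(sr^{1/2})$. So environments with such a path form, roughly, a neighbourhood of radius $s=n^{-1/6}$ of those with a geodesic through the origin. We prove that this neighbourhood has probability $O(n^{-1/3})=O(s^2)$. This is how a disc around a point in the plane behaves, and the logarithmic test function which shows that planar Brownian motion misses points then gives Theorem \ref{t:hit}.

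\noindent\textbf{The static estimate:}
Fix a direction. We must show that a nearly optimal path exists with probability $O(n^{-2/3})$, with no further loss. The weight profile across the origin is bounded below by a two-sided random walk $V$. Let $b$ be the height of the maximum of $V$ above $V(0)$. The event $b\le1$ has probability $O(n^{-2/3})$ and gives the main term. Larger values of $b$ have probability about $b^2n^{-2/3}$, and we gain two further factors.
\begin{itemize}
\item[(i)] The path is nearly optimal inside the slab of height about $b^3$. By induction this costs about $b^{-2}$. As in \cite[Section 5]{BGZ21}, we replace $V$ by a proxy computed outside the slab, which makes the two events independent.
\item[(ii)] At a scale much larger than $b^3$ the permitted shortfall is still below $b/2$. So either $V$ has a second peak far from the origin, or the profile at that scale differs from $V$ close to the origin. Each possibility costs a small power of $b^3/n$. This is Proposition \ref{p:twopeaks}, our counterpart of the two peak estimate \cite[Proposition 3.3]{BGZ21}.
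\end{itemize}
The power gained in (ii) absorbs the losses incurred in the decoupling, and makes the sum over dyadic $b$ small.

\noindent\textbf{Directions:}
The static estimate concerns paths confined to a tube around a line. We show that, at all times, a geodesic through the origin is so confined at a positive fraction of scales. The axis directions are handled by a separate and softer argument.

\subsection*{Organisation of the paper}
Section \ref{s:rw} contains the random walk estimates for Busemann profiles. Section \ref{s:geo} records moderate deviation bounds, a maximal inequality for the dynamics, and the confinement of geodesics. Theorems \ref{t:hit} and \ref{t:axis} are proved in Sections \ref{s:hit} and \ref{s:axis}. Two elementary computations are placed in Appendix \ref{s:app}.

Throughout, a \emph{scale} is a power of two, and the \emph{rotated} environment is the image of $\omega$ under $(x,y)\mapsto(-x,1-y)$. We fix $L$ and put $\cI=[L^{-2}/2,\,2L^2]$. Constants $c,C$ may depend on $L$ and may change from line to line. Statements that do not mention $t$ concern the static model.

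\section{Random Walk Comparison Estimates for the Busemann Profile}\label{s:rw}

\subsection{Busemann Functions and their Joint Law}
For $m>1$ let $\xi(m)=(m-1)^{-2}$. The Busemann function $h^m_y(x)$ is the almost sure limit of $T_{p,(x,y)}-T_{p,\bo}$ as $p$ tends to infinity in the direction $-(\xi(m),1)$. We use only finitely many values of $m$ at a time. The following facts are standard; see \cite{Sep18,FS20}. For $y'<y$,
\begin{equation}\label{e:rec}
h^m_y(x)=\max_{z\le x}\big\{h^m_{y'}(z)+T_{(z,y'+1),(x,y)}\big\}.
\end{equation}
The maximizer $Z^m_{y',y}(x)$ is unique and nondecreasing in $x$, and $Z^m_{y'',y}=Z^m_{y'',y'}\circ Z^m_{y',y}$. These maps and the increments of $h^m_y$ depend only on the weights in rows $y$ and below. The increments $I^m_x=h^m_y(x)-h^m_y(x-1)$ along a row are i.i.d.\ exponential with mean $m$, and are nondecreasing in $m$. Their joint law in $m$ is invariant under translations of $\Z^2$.

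This joint law is described by queues. For sequences $a,s$ indexed by $\Z$ let
\[
J_k=\sup_{j\le k}\Big\{\sum_{i=j}^k s_i-\sum_{i=j+1}^k a_i\Big\},\qquad
\sD(a,s)_k=s_k+(a_k-J_{k-1})^+,\qquad \sR(a,s)_k=a_k\wedge J_{k-1}.
\]
Let $1<m_1<m_2<m_3$, and let $a^1,a^2,a^3$ be independent i.i.d.\ exponential sequences with these means. We use three results from \cite[Sections 3 and 4 and the appendices]{FS20}.
\begin{itemize}
\item[(Q1)] $(I^{m_1},I^{m_2},I^{m_3})$ has the law of $\big(a^1,\ \sD(a^2,a^1),\ \sD(\sD(a^3,a^2),a^1)\big)$.
\item[(Q2)] For the inputs $(a^2,a^1)$ and each $k$, the variables $J_k$, $(\sD(a^2,a^1)_i)_{i\le k}$ and $(\sR(a^2,a^1)_i)_{i\le k}$ are mutually independent (Burke's property).
\item[(Q3)] $\sD(\sD(a^3,a^2),a^1)=\sD\big(\sD(a^3,\sR(a^2,a^1)),\,\sD(a^2,a^1)\big)$.
\end{itemize}

\begin{lemma}\label{l:joint}
Let $1<m_1<m_2<m_3$.
\begin{enumerate}
\item[(i)] $(I^{m_1}_x)_{x\ge1}$ is independent of $(I^{m_2}_x,I^{m_3}_x)_{x\le0}$, and $(I^{m_1}_x,I^{m_2}_x)_{x\ge1}$ is independent of $(I^{m_3}_x)_{x\le0}$.
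\item[(ii)] The pair $(I^{m_1},I^{m_2})$ can be realized so that every difference $I^{m_2}_x-I^{m_1}_x$ is a function of $I^{m_1}$ and of an independent sequence, nonincreasing in $I^{m_1}$. It can also be realized so that every such difference is a function of $I^{m_2}$ and of an independent sequence, nondecreasing in $I^{m_2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use (Q1), and write $d=\sD(a^2,a^1)$ and $\tilde s=\sR(a^2,a^1)$. The output of a queue up to index $0$ depends only on its input up to index $0$, which gives the first claim in (i). Next, $(a^1_x,d_x)_{x\ge1}$ is a function of $J_0$ and $(a^1_x,a^2_x)_{x\ge1}$. By (Q3), $(I^{m_3}_x)_{x\le0}$ is a function of $(a^3_x,\tilde s_x,d_x)_{x\le0}$. These two collections are independent by (Q2).

For (ii), the difference $d_k-a^1_k=(a^2_k-J_{k-1})^+$ is nonincreasing in $a^1$. For the other representation, $J_k=a^1_k+(J_{k-1}-a^2_k)^+$ gives $J_k-d_k=J_{k-1}-a^2_k$, whence
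\[
d_k-a^1_k=(d_k-J_k)^+,\qquad J_{k-1}=\tilde s_k+(J_k-d_k)^+ .
\]
Almost surely $J_j\le d_j$ for arbitrarily large $j$, so iterating the second identity yields
\[
J_k=\sup_{j>k}\Big\{\sum_{i=k+1}^{j}\tilde s_i-\sum_{i=k+1}^{j-1}d_i\Big\}.
\]
Hence $(d_k-J_k)^+$ is nondecreasing in $d$. Finally, $\tilde s$ is independent of $d$ by (Q2).
\end{proof}

\subsection{Behavior around the Maximum}
Fix $\xi\in\cI$ and let $m$ satisfy $\xi(m)=\xi$. Let $\tilde h$ denote the Busemann functions of the rotated environment, and put
\[
H^{m'}(x)=h^{m'}_0(x)-h^{m'}_0(0),\qquad G^{m'}(x)=\tilde h^{m'}_0(-x)-\tilde h^{m'}_0(0).
\]
The families $H$ and $G$ depend on rows $y\le0$ and $y\ge1$ respectively, so they are independent. For $0<\mu\le\mu_0$, where $\mu_0$ is a small constant, define
\begin{equation}\label{e:V}
V^\mu(x)=\begin{cases}H^{m-\mu}(x)+G^{m+\mu}(x),&x\ge0,\\ H^{m+\mu}(x)+G^{m-\mu}(x),&x\le0.\end{cases}
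\end{equation}
By Lemma \ref{l:joint}(i), the two sides of $V^\mu$ are independent random walks with drift $-2\mu$ away from the origin. The process $V^\mu$ is nonincreasing in $\mu$, and rotating the environment turns $V^\mu(x)$ into $V^\mu(-x)$.

The second part of the next proposition bounds the two possibilities described in item (ii) of Section \ref{s:outline}.

\begin{proposition}\label{p:twopeaks}
Let $0<\mu<\mu'\le\mu_0$, $R=\mu^{-2}$ and $b\ge1$.
\begin{enumerate}
\item[(i)] $\P\big(\max_{|x|\le R}V^\mu(x)\le b\big)\le Cb^2\mu^2$.
\item[(ii)] Suppose $\zeta:=\mu'b\le1$, and put $w=b^2\zeta^{-2/3}$, so that $w\le(\mu')^{-2}$. Let $\cD$ be the event that $V^\mu\le3b$ on $[-R,R]$ and that at least one of the following holds:
\begin{itemize}
\item $V^\mu(x)\ge0$ for some $x$ with $w\le|x|\le R$;
\item $V^\mu(x)-V^{\mu'}(x)\ge b/4$ for some $x$ with $|x|\le w$.
\end{itemize}
Then $\P(\cD)\le C\zeta^{1/3}b^2\mu^2$.
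\end{enumerate}
\end{proposition}

\begin{proof}
Let $\cB_+$ and $\cB_-$ be the events that $V^\mu\le3b$ on $[0,R]$ and on $[-R,0]$. They are independent, and each has probability at most $Cb\mu$ by Lemma \ref{l:ballot}(i). This proves (i). By Lemma \ref{l:ballot}(ii), the first alternative in (ii) contributes at most $C(b/\sqrt w)b^2\mu^2=C\zeta^{1/3}b^2\mu^2$.

The difference $V^\mu-V^{\mu'}$ is the sum of a part coming from $H$ and a part coming from $G$. Both are nonnegative and grow with $|x|$ on each side. By rotation symmetry it suffices to treat the part coming from $H$, which on $[-w,w]$ is at most the larger of
\[
\Delta_+=\sum_{0<x\le w}\big(I^{m-\mu}_x-I^{m-\mu'}_x\big),\qquad
\Delta_-=\sum_{-w<x\le0}\big(I^{m+\mu'}_x-I^{m+\mu}_x\big).
\]
By Lemma \ref{l:joint}(i), applied to both $H$ and $G$, the pair $(\Delta_+,\cB_+)$ is independent of $\cB_-$. Use the second representation in Lemma \ref{l:joint}(ii), and condition on $G$ and on the auxiliary sequence. Then $\Delta_+$ is an increasing function of the i.i.d.\ sequence $I^{m-\mu}$, while $\cB_+$ is a decreasing event. The Harris inequality, together with the independence of $G$ and the auxiliary sequence, gives
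\[
\E[\Delta_+\one_{\cB_+\cap\cB_-}]\le\E[\Delta_+]\,\P(\cB_+)\P(\cB_-)\le C\mu'w\,b^2\mu^2 .
\]
The same bound holds for $\Delta_-$. Indeed $(\Delta_-,\cB_-)$ is independent of $\cB_+$, and in the first representation $\Delta_-$ is decreasing and $\cB_-$ is increasing in $I^{m+\mu}$. Markov's inequality at level $b/8$ now bounds the contribution of the second alternative by $C(\mu'w/b)b^2\mu^2=C\zeta^{1/3}b^2\mu^2$.
\end{proof}

\section{Estimates on the Weight and Geometry of Optimal Paths}\label{s:geo}

\subsection{Moderate Deviation Estimates}
Let $\Lambda(v)=(\sqrt{v_1}+\sqrt{v_2})^2$. Writing $\theta(v)=v_2/|v|$ and $\psi(\theta)=\sqrt{\theta(1-\theta)}$, we have
\begin{equation}\label{e:psi}
\Lambda(v)=|v|\big(1+2\psi(\theta(v))\big),\qquad \psi''(\theta)=-\tfrac14\big(\theta(1-\theta)\big)^{-3/2}.
\end{equation}
In particular, if $|a|$ and $|a'|$ are both comparable to $r$, then
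\begin{equation}\label{e:concave}
\Lambda(a+a')-\Lambda(a)-\Lambda(a')\ge cr\big(\theta(a)-\theta(a')\big)^2 .
\end{equation}
We quote the following tail bounds, in weaker forms than are known.

\begin{theorem}\label{t:md}
The following hold for all $s\ge1$.
\begin{enumerate}
\item[(i)] For all $u\preceq v$, $\P\big(|T_{u,v}-\Lambda(v-u)|\ge s\sqrt{1+|v-u|}\big)\le Ce^{-cs}$.
\item[(ii)] Let $u$ and $v$ range over two horizontal segments of length $r^{2/3}$, placed so that both coordinates of $v-u$ are comparable to $r$. For large $r$,
\[
\P\Big(\max_{u,v}|T_{u,v}-\Lambda(v-u)|\ge sr^{1/3}\Big)\le Ce^{-cs}.
\]
\item[(iii)] Let $m$ lie in a compact subset of $(1,\infty)$, let $r=y-y'$ and $x'=x-\lfloor\xi(m)r\rfloor$, and put $X=h^m_y(x)-h^m_{y'}(x')$. For $s\le r^{1/3}$,
\[
\P\big(|Z^m_{y',y}(x)-x'|\ge sr^{2/3}\big)+\P\big(|X-\E X|\ge sr^{1/3}\big)\le Ce^{-cs}.
\]
\end{enumerate}
\end{theorem}

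Part (i), which is uniform in the slope, follows from the identification of $T_{u,v}$ with a Laguerre eigenvalue \cite{Joh00} and from \cite[Theorem 2]{LR10}. Part (ii) is contained in \cite[Theorems 4.1 and 4.2]{BGZ21}. Part (iii) consists of the exit point and passage time bounds for stationary LPP in the characteristic direction; see \cite{Bha20,EJS23,EGO}.

\subsection{Bounds that are Uniform in Time}
Suppose an event $\mathcal A$ depends on the weights in a finite set $U$. Given the clocks, the configuration after each ring has the static law. Therefore
\begin{equation}\label{e:union}
\P(\omega^t\in\mathcal A\text{ for some }t\in[0,1])\le(1+|U|)\,\P(\mathcal A).
\end{equation}
When this is too wasteful we use the next lemma, whose proof is the forward-backward martingale argument of Lyons and Zheng \cite{LZ88}. Lipschitz constants and gradients refer to the Euclidean norm on weights.

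\begin{lemma}\label{l:max}
Let $f$ be a bounded Lipschitz function of finitely many weights. Then
\begin{equation}\label{e:max}
\E\sup_{t\in[0,1]}f(\omega^t)^2\le C\big(\E f^2+\E|\nabla f|^2\big).
\end{equation}
Consequently, if $F$ is a $\lambda$-Lipschitz function of finitely many weights, then for all $y\in\R$,
\begin{equation}\label{e:lip}
\P\Big(\sup_{t\in[0,1]}F(\omega^t)\ge y+\lambda\Big)\le C\,\P(F\ge y).
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal L$ be the generator of the dynamics. By reversibility, each of
\[
M_t=f(\omega^t)-f(\omega^0)-\int_0^t\mathcal Lf(\omega^s)\,ds,\qquad
\hat M_t=f(\omega^{1-t})-f(\omega^1)-\int_{1-t}^1\mathcal Lf(\omega^s)\,ds
\]
is a martingale in its own filtration. At time $1$ each has second moment $2\sum_v\E\operatorname{Var}_v(f)$, where $\operatorname{Var}_v$ is the variance in $\omega_v$ alone. The Poincar\'e inequality for the exponential law bounds this by $8\E|\nabla f|^2$. Since $2(f(\omega^t)-f(\omega^0))=M_t-\hat M_1+\hat M_{1-t}$, Doob's inequality gives \eqref{e:max}. For \eqref{e:lip}, take $f=\min\{1,(F-y)^+/\lambda\}$. Both $f$ and $|\nabla f|$ are at most $\one_{F\ge y}$ almost everywhere.
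\end{proof}

\subsection{Transversal Fluctuations at Most Scales}\label{s:tube}
Let $e$ be the vertical edge from $(0,0)$ to $(0,1)$, and let $\S_r$ be the slab formed by the rows $1-r,\dots,r$. For a path that contains $e$ and crosses $\S_r$, let $(u_r,1-r)$ and $(v_r,r)$ be its first and last vertices in $\S_r$. Given a scale $n$ and a constant $K$, set
\[
\eps=10^{-3},\qquad r_0=\text{the least scale}\ge n^{1/100},\qquad K_r=K(n/r)^{\eps}.
\]
The path is \emph{$(n,\xi)$-straight up to $r$} if
\begin{equation}\label{e:tube}
|u_\ell+\xi\ell|\le K_\ell\ell^{2/3}\quad\text{and}\quad|v_\ell-\xi\ell|\le K_\ell\ell^{2/3}\qquad\text{for all scales }\ell\in[r_0,r].
\end{equation}
A union bound over times and directions would force $K$ to grow with $n$, which we cannot afford. We keep $K$ constant by giving up some of the scales.

\begin{proposition}\label{p:tube}
Let $K$ be sufficiently large. For all large $N$ the following holds with probability at least $1-1/N$. Let $t\in[0,1]$, and let $\gamma$ be a geodesic of $\omega^t$ from $-Q_N$ to $Q_N$ containing $e$. Then for at least half of the scales $n\in[N^{1/40},N^{1/20}]$, there is $\xi_n\in\cI\cap n^{-1/3}\Z$ such that $\gamma$ is $(n,\xi_n)$-straight up to $n$.
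\end{proposition}

\begin{proof}
The first step is a version of Newman's straightness argument \cite{New95}. The second refines it by a maximum principle across scales.

\noindent\textbf{Step 1.}
By Theorem \ref{t:md}(i) and \eqref{e:union}, outside an event of probability $N^{-2}$ we have
\[
|T_{u,v}-\Lambda(v-u)|\le\sqrt{1+|v-u|}\,\log^2N
\]
for all $t\in[0,1]$ and all $u\preceq v$ in $[-LN,LN]^2$. If a geodesic passes through $u,w,v$ in this order, then $T_{u,w}+T_{w,v}\ge T_{u,v}$. So if $|w-u|$ and $|v-w|$ are comparable to $r$, \eqref{e:concave} gives
\begin{equation}\label{e:angle}
|\theta(w-u)-\theta(v-w)|\le Cr^{-1/4}\log N .
\end{equation}
Note that $\theta(v-u)$ lies between $\theta(w-u)$ and $\theta(v-w)$.

Let $\gamma$ run from $p$ to $q$, and let $w\succ\bo$ be a vertex of $\gamma$ with $|w|\le|q|/2$. Join $w$ to $q$ by a sequence of vertices of $\gamma$ whose norms have successive ratios in $[2,4]$. Applying \eqref{e:angle} with $u=\bo$ along this sequence gives $|\theta(w)-\theta(q)|\le C|w|^{-1/4}\log N$. The same reasoning applies to the part of $\gamma$ before $\bo$, and \eqref{e:angle} for $p,\bo,q$ compares $\theta(-p)$ with $\theta(q)$. Let $\xi$ be the point of $N^{-1}\Z$ nearest to $q_1/q_2$. We conclude that
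\begin{equation}\label{e:crude}
|v_r-\xi r|+|u_r+\xi r|\le Cr^{3/4}\log N\qquad\text{for }\log^5N\le r\le N^{1/2}.
\end{equation}
In the rest of the proof, $r$ ranges over the scales in this interval.

\noindent\textbf{Step 2.}
Fix $\xi\in\cI$, and write $\bar a=a_1-\xi a_2$ for $a\in\Z^2$. Let $\Xi_r$ be the least number $\ge1$ such that
\[
|T_{a,a'}-\Lambda(a'-a)|\le\Xi_r\,r^{1/3}\big(1+(|\bar a|+|\bar a'|)r^{-2/3}\big)
\]
whenever $a\preceq a'$ lie on two different rows among $r/2,r,2r$ and $|\bar a|,|\bar a'|\le\xi r/10$. Theorem \ref{t:md}(ii), summed over pairs of segments, gives $\E e^{c\Xi_r}\le C$. Variables $\Xi_r$ whose indices differ by powers of $8$ depend on disjoint rows. Hence, for a large constant $C'$,
\[
\P\Big(\sum_r\Xi_r>C'\log N\Big)\le N^{-10}.
\]
By \eqref{e:union}, outside an event of probability $N^{-2}$ we have $\sum_r\Xi_r\le C'\log N$ for all $t\in[0,1]$ and all $\xi\in\cI\cap N^{-1}\Z$, in both the original and the rotated environments.

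\noindent\textbf{Step 3.}
Take $\gamma$ and $\xi$ as in Step 1, and put $d_r=(v_r-\xi r)r^{-2/3}$. For a scale $n\in[N^{1/40},N^{1/20}]$ define
\[
D(n)=\max_r\ \min\{(r/n)^\eps,(n/r)^{1/10}\}\,|d_r| .
\]
By \eqref{e:crude}, $|d_r|\le Cr^{1/12}\log N$. Thus the terms with the smallest and the largest $r$ are both less than $1$ for large $N$. If $D(n)>1$, the maximum is therefore attained at an interior scale $r$, and there
\[
|d_{r/2}|\le2^\eps|d_r|,\qquad|d_{2r}|\le2^{1/10}|d_r| .
\]
Consider the vertices $(v_{r/2},r/2)$, $(v_r,r)$ and $(v_{2r},2r)$ of $\gamma$. The horizontal displacements per row of the two chords joining them differ by
\[
r^{-1/3}\big|3d_r-2^{1/3}d_{r/2}-2^{2/3}d_{2r}\big|\ \ge\ 0.03\,r^{-1/3}|d_r|,
\]
since $2^{1/3+\eps}+2^{2/3+1/10}<2.97$. By \eqref{e:crude} the definition of $\Xi_r$ applies to these vertices. With \eqref{e:concave} it gives $c\,d_r^2\le C\,\Xi_r(1+|d_r|)$, so $|d_r|\le C\Xi_r$. In all cases, then,
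\[
D(n)\le1+C\sum_r\min\{(r/n)^\eps,(n/r)^{1/10}\}\,\Xi_r .
\]
Summing over $n$ gives $\sum_nD(n)\le C\log N$. There are at least $c\log N$ scales $n$, so if $K$ is large then $D(n)\le K-1$ for three quarters of them. The same holds for the quantity defined from $u_r$. For the scales at which both bounds hold, let $\xi_n$ be the point of $n^{-1/3}\Z$ nearest to $\xi$. Since $|\xi-\xi_n|\ell\le\ell^{2/3}$ for $\ell\le n$, we obtain \eqref{e:tube}.
\end{proof}

\section{Hitting Probability Upper Bound: Proof of Theorem \ref{t:hit}}\label{s:hit}

We keep the notation of Section \ref{s:tube}. For a path $\gamma$ that contains $e$ and crosses $\S_\ell$, its \emph{deficit} at scale $\ell$ is
\[
\dfc_\ell(\gamma)=T_{(u_\ell,1-\ell),(v_\ell,\ell)}-\wt(\gamma\cap\S_\ell).
\]
Fix a scale $n$, a direction $\xi\in\cI$ and a small $\delta>0$, and put
\[
a_\ell=\delta\,\ell^{1/2}n^{-1/6}.
\]
For a scale $r\in[r_0,n]$, let $\cE_r=\cE_r(n,\xi)$ be the event that some path crossing $\S_r$ contains $e$, is $(n,\xi)$-straight up to $r$, and satisfies $\dfc_\ell\le a_\ell$ for all scales $\ell\in[r_0,r]$. This event depends only on the weights in $\S_r$, and it decreases as $r$ increases. The next proposition is the main estimate of the paper.

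\begin{proposition}\label{p:static}
For every sufficiently large $K$ there are $\delta>0$ and $C$ such that $\P(\cE_n(n,\xi))\le Cn^{-2/3}$ for all large scales $n$ and all $\xi\in\cI$.
\end{proposition}

We first deduce the theorem from it.

\begin{proof}[Proof of Theorem \ref{t:hit}]
We may assume that $N$ is large. A geodesic leaves $\bo$ along either $e$ or its mirror image in the diagonal, so by symmetry it suffices to treat geodesics containing $e$. Fix $K$ and $\delta$ for which Propositions \ref{p:tube} and \ref{p:static} both hold. Define
\[
\Phi_n=\min_\gamma\ \max_{r_0\le\ell\le n}\frac{\dfc_\ell(\gamma)}{a_\ell},\qquad f_n=(1-\Phi_n)^+ .
\]
Here $\gamma$ ranges over the finitely many paths across $\S_n$ that contain $e$ and are $(n,\xi)$-straight up to $n$ for some $\xi\in\cI\cap n^{-1/3}\Z$. There are at most $Cn^{1/3}$ such directions, so Proposition \ref{p:static} gives
\begin{equation}\label{e:small}
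\P(\Phi_n\le1)\le Cn^{-1/3}.
\end{equation}
By \eqref{e:tube}, the paths appearing in $\dfc_\ell(\gamma)$ have at most $C\ell$ vertices. Thus $\dfc_\ell(\gamma)/a_\ell$ is a maximum of linear functions of $\omega$, each of norm at most $C\ell^{1/2}/a_\ell\le Cn^{1/6}$. It follows that $\Phi_n$ is $Cn^{1/6}$-Lipschitz, and that almost everywhere
\[
f_n+|\nabla f_n|\le Cn^{1/6}\one_{\Phi_n\le1}.
\]

Let $k\ge c\log N$ be the number of scales in $[N^{1/40},N^{1/20}]$, and let $f=\frac2k\sum_nf_n$, with the sum over these scales. By \eqref{e:small},
\[
\E f^2+\E|\nabla f|^2\le\frac{C}{k^2}\sum_{n,n'}(nn')^{1/6}\max(n,n')^{-1/3}\le\frac Ck .
\]
All deficits of a geodesic vanish. So on the event of Proposition \ref{p:tube}, if $\omega^t$ has a geodesic from $-Q_N$ to $Q_N$ containing $e$, then $f_n(\omega^t)=1$ for at least half of the scales, and $f(\omega^t)\ge1$. By \eqref{e:max}, the probability that such a $t\in[0,1]$ exists is at most $C/k+1/N$.
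\end{proof}

The rest of this section proves Proposition \ref{p:static}.

\noindent\textbf{Choice of Parameters:}
Let $m$ satisfy $\xi(m)=\xi$, and put
\[
\mu_\ell=C_0K_\ell\,\ell^{-1/3}.
\]
This decreases with $\ell$, and for $\ell\ge r_0$ it tends to $0$ as $n\to\infty$. We choose $C_0,C_1\ge1$, depending only on $L$, so that for large $n$
\begin{equation}\label{e:C0}
5K_\ell\ell^{2/3}\le|\xi(m\pm\mu_\ell)-\xi|\,\ell\le(C_1-4)K_\ell\ell^{2/3},\qquad r_0\le\ell\le n.
\end{equation}
We will then take $K$ large, next $\delta$ small, and finally $n$ large. Below, $c$ and $C$ do not depend on $K$, $\delta$ or $n$.

\subsection{Approximation by Profiles outside a Slab}
For a scale $\rho$, define $V^\mu_\rho$ as in \eqref{e:V}, but with $h_0(\cdot)$ and $\tilde h_0(\cdot)$ replaced by
\[
h_{-\rho}(\cdot-\lfloor\xi\rho\rfloor)\quad\text{and}\quad\tilde h_{-\rho}(\cdot-\lfloor\xi\rho\rfloor).
\]
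Put $V_0^\mu=V^\mu$. The family $(V^\mu_\rho)_\mu$ has the same law as $(V^\mu)_\mu$, and it is independent of the weights in $\S_\rho$. It will serve as the proxy for $V^\mu$.

Write $\rho^-=\rho/2$ for $\rho>r_0$, and $r_0^-=0$. For a scale $\rho\in[r_0,n]$, let $\cR_\rho$ be the event that the following hold for every $\mu\in\{\mu_\ell:\rho\le\ell\le n\}$.
\begin{itemize}
\item[(R1)] For $m'=m\pm\mu$ and $|x+\xi\rho^-|\le C_1Kn^{2/3}$, in both the original and the rotated environments,
\[
\big|Z^{m'}_{-\rho,-\rho^-}(x)-x+\xi(m')(\rho-\rho^-)\big|\le K_\rho\rho^{2/3}.
\]
\item[(R2)] $|V^\mu_\rho(x)-V^\mu_{\rho^-}(x)|\le K_\rho\rho^{1/3}$ for all $|x|\le n^{2/3}$.
\end{itemize}

\begin{lemma}\label{l:reg}
The event $\cR_\rho$ is independent of the weights in $\S_{\rho^-}$, and
$\P(\cR_\rho^c)\le CK(n/\rho)e^{-cK_\rho}$.
\end{lemma}

\begin{proof}
Both conditions depend only on rows $y\le-\rho^-$ and $y\ge\rho^-+1$, which gives the independence. Fix $\mu$ and $m'$, and consider the grid of multiples of $\lfloor\rho^{2/3}\rfloor$. For (R1), apply Theorem \ref{t:md}(iii) with $s=K_\rho/2$ at the grid points, and extend to the other points by monotonicity in $x$.

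For (R2), let
\[
F(x)=h^{m'}_{-\rho^-}(x-\lfloor\xi\rho^-\rfloor)-h^{m'}_{-\rho}(x-\lfloor\xi\rho\rfloor).
\]
The difference in (R2) is a sum of two terms of the form $F(x)-F(0)$, one from each environment. So it suffices to keep $F$ within $K_\rho\rho^{1/3}/4$ of its mean, which does not depend on $x$. The variable $F(x)$ differs from a variable $X$ as in Theorem \ref{t:md}(iii) by a sum of at most $CK_\rho\rho^{2/3}$ i.i.d.\ exponential increments. Therefore
\[
\P\big(|F(x)-\E F(x)|\ge K_\rho\rho^{1/3}/8\big)\le Ce^{-cK_\rho}.
\]
Between consecutive grid points, $F$ changes by the difference of two centered random walks with at most $\rho^{2/3}$ steps. This change exceeds $K_\rho\rho^{1/3}/8$ with probability at most $Ce^{-cK_\rho}$.

There are at most $CK(n/\rho)^{2/3}$ relevant grid points and $1+\log_2(n/\rho)$ values of $\mu$. A union bound finishes the proof.
\end{proof}

The next lemma converts small deficits into upper bounds on the random walks.

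\begin{lemma}\label{l:compare}
On $\cE_r\cap\bigcap_{r_0\le\rho\le r}\cR_\rho$, we have $V^{\mu_\ell}(x)\le a_\ell$ for every scale $\ell\in[r_0,r]$ and all $|x|\le\ell^{2/3}$.
\end{lemma}

\begin{proof}
Let $\gamma$ be a path as in the definition of $\cE_r$. Write $\tau(z,x)=T_{(z,1-\ell),(x,0)}$ and $\tau'(x)=T_{(x,1),(v_\ell,\ell)}$. Comparing $\gamma$ with the best path that moves from row $0$ to row $1$ in column $x$, we get
\begin{equation}\label{e:local}
\big[\tau(u_\ell,x)-\tau(u_\ell,0)\big]+\big[\tau'(x)-\tau'(0)\big]\le\dfc_\ell(\gamma)\le a_\ell .
\end{equation}
Suppose $x\ge0$, and let $m'=m-\mu_\ell$ and $z=Z^{m'}_{-\ell,0}(x)$. Compose the bounds (R1) for $\rho=r_0,2r_0,\dots,\ell$. By \eqref{e:C0}, the intermediate points stay in the range where (R1) applies. Since $\sum_{\rho\le\ell}K_\rho\rho^{2/3}\le3K_\ell\ell^{2/3}$, we obtain
\[
z\le x-\xi(m')\ell+3K_\ell\ell^{2/3}\le-\xi\ell-K_\ell\ell^{2/3}\le u_\ell .
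\]
A path from $(z,1-\ell)$ to $(x,0)$ must therefore meet any path from $(u_\ell,1-\ell)$ to $(0,0)$. Exchanging their ends at a common vertex gives
\[
\tau(z,x)+\tau(u_\ell,0)\le\tau(z,0)+\tau(u_\ell,x).
\]
Together with \eqref{e:rec}, this yields
\[
H^{m-\mu_\ell}(x)\le\tau(z,x)-\tau(z,0)\le\tau(u_\ell,x)-\tau(u_\ell,0).
\]
For $x\le0$ take $m'=m+\mu_\ell$. Now $z\ge u_\ell$, the two paths again meet, and the same inequality holds with $H^{m+\mu_\ell}$ on the left. Thus the $H$ term of $V^{\mu_\ell}(x)$ is at most the first bracket in \eqref{e:local}. The same argument in the rotated environment bounds the $G$ term by the second bracket.
\end{proof}

\subsection{Proof of Proposition \ref{p:static}}
Write $q(r)=\P(\cE_r)$. We show by induction over the scales $r\in[r_0,n]$ that
\begin{equation}\label{e:ind}
q(r)\le A\mu_r^2
\end{equation}
for a constant $A\ge1$ specified in Step 3. The case $r=n$ is the proposition. Fix $r$, assume \eqref{e:ind} at all smaller scales, and let $\cR=\bigcap_{r_0\le\rho\le r}\cR_\rho$.

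\noindent\textbf{Step 1: Irregular environments.}
For $\rho>r_0$ we have $\cE_r\subseteq\cE_{\rho/2}$, and the latter event is independent of $\cR_\rho$. Also $\mu_{\rho/2}^2\le2(n/\rho)\mu_r^2$. By Lemma \ref{l:reg} and the induction hypothesis,
\begin{equation}\label{e:irr}
\begin{split}
\P(\cE_r\setminus\cR)&\le\P(\cR_{r_0}^c)+A\mu_r^2\sum_{r_0<\rho\le r}CK(n/\rho)^2e^{-cK(n/\rho)^\eps}\\
&\le\mu_r^2+\tfrac14A\mu_r^2 .
\end{split}
\end{equation}
The last inequality holds once $K$, and then $n$, are large.

\noindent\textbf{Step 2: Decomposition by the height of the maximum.}
Put $R=\mu_r^{-2}\le r^{2/3}$ and $B=\max_{|x|\le R}V^{\mu_r}(x)$. Proposition \ref{p:twopeaks}(i) gives
\begin{equation}\label{e:main}
\P(B\le1)\le C\mu_r^2 .
\end{equation}
On $\cE_r\cap\cR$ we have $B\le a_r$ by Lemma \ref{l:compare}. It remains to bound the probability of
\[
\mathcal F_b=\cE_r\cap\cR\cap\{b<B\le2b\}
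\]
for each power of two $b$ with $1\le b<a_r$. There is no such $b$ when $r=r_0$, which takes care of the base of the induction. Fix $b$, and put $\beta=b^3/n\le\delta^3$. We attach two scales to $b$.

The larger one, $\ell$, is the greatest scale with $a_\ell\le b/2$. For $\delta\le1/3$ it satisfies $b^2n^{1/3}\le\ell<r$. In particular $\ell\ge r_0$ and $\ell\ge b^3\beta^{-1/3}$. Hence
\begin{equation}\label{e:zeta}
\zeta:=\mu_\ell b\le C_0K\beta^{1/9-\eps}\le C_0K\beta^{1/10},
\end{equation}
which is at most $1$ for small $\delta$. Let $w=b^2\zeta^{-2/3}$, so that $w\le\mu_\ell^{-2}\le\ell^{2/3}$.

The smaller one, $r'$, is the greatest scale $\ge r_0$ with $40K_{r'}(r')^{1/3}\le b$. If there is none, set $r'=0$, let $\cE_0$ be the whole space, and put $q(0)=1$. In either case $r'<\ell$. Summing (R2) over $\rho\le r'$, we find that on $\cR$
\begin{equation}\label{e:proxy}
|V^\mu(x)-V^\mu_{r'}(x)|\le b/8\qquad\text{for }|x|\le R\text{ and }\mu\in\{\mu_r,\mu_\ell\}.
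\end{equation}
Here we used $\sum_{\rho\le r'}K_\rho\rho^{1/3}\le5K_{r'}(r')^{1/3}$.

On $\mathcal F_b$ we have $V^{\mu_r}\le2b$ on $[-R,R]$, and $V^{\mu_r}(x)>b$ for some $|x|\le R$. If $|x|\le w$, Lemma \ref{l:compare} gives $V^{\mu_\ell}(x)\le a_\ell\le b/2$, and so
\[
V^{\mu_r}(x)-V^{\mu_\ell}(x)\ge b/2 .
\]
Whether or not $|x|\le w$, it follows from \eqref{e:proxy} that the event $\cD$ of Proposition \ref{p:twopeaks}(ii), with $\mu=\mu_r$ and $\mu'=\mu_\ell$, occurs for the proxies $V_{r'}^{\mu_r}$ and $V_{r'}^{\mu_\ell}$. These are independent of $\cE_{r'}$, and $\cE_r\subseteq\cE_{r'}$. Therefore, by \eqref{e:zeta},
\begin{equation}\label{e:Fb}
\P(\mathcal F_b)\le q(r')\cdot C\zeta^{1/3}b^2\mu_r^2\le CK\beta^{1/30}\,q(r')b^2\,\mu_r^2 .
\end{equation}

\noindent\textbf{Step 3: Closing the induction.}
We claim that
\begin{equation}\label{e:inner}
q(r')b^2\le CAK^8\beta^{-1/100}.
\end{equation}
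Suppose first that $r'\ge r_0$. By maximality $b\le80K_{r'}(r')^{1/3}$, so the induction hypothesis gives $q(r')b^2\le CAK_{r'}^4$. The same bound on $b$ gives $\beta\le CK^3(r'/n)^{1-3\eps}$, and hence $K_{r'}\le CK^2\beta^{-2\eps}$. This proves \eqref{e:inner}, since $8\eps<1/100$.

If $r'=0$, then $b\le40K_{r_0}r_0^{1/3}\le CKn^{\eps+1/300}$. Thus $b^2\le CK^2n^{0.009}$ and $\beta\le CK^3n^{-0.98}$, and \eqref{e:inner} again follows.

Insert \eqref{e:inner} into \eqref{e:Fb} and sum over $b$. The values of $\beta$ form a geometric progression bounded by $\delta^3$, so
\[
\sum_b\P(\mathcal F_b)\le CAK^9\delta^{7/100}\mu_r^2\le\tfrac14A\mu_r^2
\]
once $\delta$ is small in terms of $K$. Adding \eqref{e:irr} and \eqref{e:main} gives
\[
q(r)\le(C+1)\mu_r^2+\tfrac12A\mu_r^2,
\]
where $C$ is the constant in \eqref{e:main}. Taking $A=2(C+1)$ proves \eqref{e:ind}. \qed

\section{Ruling out the Axis Directions: Proof of Theorem \ref{t:axis}}\label{s:axis}

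By translation invariance and stationarity, we may take $u=\bo$ and $t\in[0,1]$. For a geodesic as in the theorem put $k_j=\min(v^{(j)}_1,v^{(j)}_2)$. The proof has two parts. We first show that a geodesic cannot stay extremely close to an axis.

\begin{lemma}\label{l:thin}
Almost surely, for all $t\in[0,1]$, every semi-infinite geodesic from $\bo$ that is not a straight ray satisfies $k_j>j^{1/4}$ for all large $j$.
\end{lemma}

\begin{proof}
By symmetry, suppose that $v^{(j)}_2\le p:=\lfloor j^{1/4}\rfloor$ for infinitely many $j$. The geodesic has a vertical step, and for large $j$ the first one lies to the left of column $2^{j/2}$. The range $[2^{j/2},2^{j-1}]$ contains more than $p$ disjoint intervals of the form $[2^i,2^{i+p^2}]$. So over one of these intervals of columns the geodesic stays in a single row $y$, with $1\le y\le p$. It entered this row from row $y-1$ at some column $x^*\le2^i$. Put
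\[
U(x)=\sum_{z=1}^x\big(\omega_{(z,y-1)}-\omega_{(z-1,y)}\big).
\]
Postponing the vertical step from column $x^*$ to a column $x\le2^{i+p^2}$ changes the weight by $U(x)-U(x^*)$, which must be nonpositive. Hence, with $x_s=2^{i+sp}$,
\[
F_{i,y}:=\max_{1\le s\le p}\ x_s^{-1/2}\Big(U(x_s)-\max_{0\le x\le x_0}U(x)\Big)\le0 .
\]

The function $F_{i,y}$ is $2$-Lipschitz. In the static model $U$ is a centered random walk. The events $U(x_s)-U(x_{s-1})\ge4\sqrt{x_s}$, for $1\le s\le p$, are independent, and each has probability at least $c$. By Kolmogorov's inequality,
\[
\P\Big(\max_{x\le x_{s-1}}|U(x)|>\sqrt{x_s}/2\Big)\le C2^{-p}.
\]
Therefore $\P(F_{i,y}\le2)\le(1-c)^p+Cp2^{-p}$. By \eqref{e:lip} applied to $-F_{i,y}$, the probability that $F_{i,y}(\omega^t)\le0$ for some $t\in[0,1]$ is at most $Ce^{-cp}$. This is summable over $i\le j$, $y\le p$ and $j$, so the Borel--Cantelli lemma gives the result.
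\end{proof}

Once a geodesic has moved this far from the axes, concavity of $\Lambda$ keeps it from drifting back.

\begin{proof}[Proof of Theorem \ref{t:axis}]
Consider pairs $\bo\preceq a\preceq a'$ with $|a|=2^j$, $|a'|=2^{j+1}$ and $k:=\min(a_1',a_2')>j^{1/4}$. For given $j$ and $k$ there are at most $2(k+1)$ such pairs. Each of $T_{\bo,a}$, $T_{a,a'}$ and $T_{\bo,a'}$ is $C2^{j/2}$-Lipschitz. By Theorem \ref{t:md}(i) and \eqref{e:lip}, the probability that one of them differs from the corresponding value of $\Lambda$ by more than $C2^{j/2}k^{1/10}$ at some time in $[0,1]$ is at most $Ce^{-ck^{1/10}}$. These bounds are summable over all the pairs. So almost surely this happens for no pair with $j$ large.

By Lemma \ref{l:thin}, this applies to $a=v^{(j)}$ and $a'=v^{(j+1)}$ for all large $j$. Since $a$ lies on a geodesic from $\bo$ to $a'$,
\begin{equation}\label{e:kink}
\Lambda(a')-\Lambda(a)-\Lambda(a'-a)\le C2^{j/2}k_{j+1}^{1/10}.
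\end{equation}
Write $\theta_j=\theta(v^{(j)})$ and $\bar\theta_j=\min(\theta_j,1-\theta_j)=2^{-j}k_j$. The number $\theta_{j+1}$ is the average of $\theta_j$ and $\theta(a'-a)$, so both lie within $\bar\theta_{j+1}$ of it. On the interval between them, \eqref{e:psi} gives $-\psi''\ge c\,\bar\theta_{j+1}^{-3/2}$. The left side of \eqref{e:kink} is therefore at least $c2^j(\theta_{j+1}-\theta_j)^2\bar\theta_{j+1}^{-3/2}$, and we obtain
\[
|\bar\theta_{j+1}-\bar\theta_j|\le|\theta_{j+1}-\theta_j|\le Ck_{j+1}^{-1/5}\,\bar\theta_{j+1}.
\]
Since $k_j\to\infty$, the ratio $\bar\theta_j/\bar\theta_{j+1}$ tends to $1$. Hence $k_j=2^j\bar\theta_j$ grows geometrically, and $\sum_jk_j^{-1/5}<\infty$. The product of the ratios then converges, so $\bar\theta_j$ has a positive limit.
\end{proof}

\appendix
\section{Random Walk Calculations}\label{s:app}

\begin{lemma}\label{l:ballot}
Let $V$ be one side of the walk $V^\mu$ in \eqref{e:V}, let $R=\mu^{-2}$, and let $b\ge1$.
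\begin{enumerate}
\item[(i)] For $1\le k\le R$, $\P(V\le b\text{ on }[0,k])\le Cb/\sqrt k$.
\item[(ii)] For $1\le w\le R$, $\P\big(V\le3b\text{ on }[0,R],\ V(x)\ge0\text{ for some }x\in[w,R]\big)\le Cb^2/\sqrt{wR}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $V(j)=(m-\mu)\Gamma_j-(m+\mu)\Gamma_j'$, where $\Gamma_j,\Gamma'_j$ are independent gamma variables of shape $j$. The variable $\log(\Gamma_j/\Gamma_j')$ is symmetric and has density at most $C\sqrt j$. Thus $\P(V(j)\le0)\le\frac12+C\mu\sqrt j$. Let $\sigma$ be the first time at which $V>0$. The Sparre Andersen identity, with $z=1-1/(2k)$, gives
\[
\E[\sigma\wedge k]\le2\sum_{i\ge0}z^i\P(\sigma>i)=2\exp\Big(\sum_{j\ge1}\frac{z^j}{j}\P(V(j)\le0)\Big)\le C\sqrt k\,e^{C\mu\sqrt k}\le C\sqrt k .
\]
The ascending ladder heights of $V$ are exponential with mean $m-\mu$. So the expected number of ladder epochs needed to exceed $b$ is at most $Cb$. If $V\le b$ on $[0,k]$, then these epochs, each truncated at $k$, have total length at least $k$. Wald's identity and Markov's inequality give (i).

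For (ii), let $\sigma'$ be the first $x\ge w$ with $V(x)\ge0$. If $\sigma'\le R/2$, then $V\le3b$ on $[0,w]$, and the walk restarted at $\sigma'$ stays below $3b$ for at least $R/2$ steps. By (i) and the strong Markov property, this has probability at most $C(b/\sqrt w)(b/\sqrt R)$.

If $\sigma'>R/2$, then $V\le3b$ on $[0,R/4]$ and $\max_{[R/2,R]}V\in[0,3b]$. The increment of $V$ over $[R/4,R/2]$ has density at most $C/\sqrt R$ and is independent of the steps outside that interval. So this case has probability at most $C(b/\sqrt R)^2$.
\end{proof}

\end{document}
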